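\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Lip}{\mathrm{Lip}}

\title{Entropy inequalities for Gibbs measures:\\ From Poincar\'e to logarithmic Sobolev}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a Gibbs measure with a non-negative pair potential on arbitrary spin spaces. Under a non-degeneracy assumption, we prove that the Poincar\'e inequality, a Bernstein-type transportation inequality and the $L^1$-log-Sobolev inequality are equivalent, when each is required for all boundary conditions. Hard constraints are allowed. The constants depend neither on the number of neighbours of a site nor on a lower bound for the marginals. In particular, the entropy inequality holds under Dobrushin's uniqueness condition, and also under coupling independence. Without non-degeneracy, Dobrushin's condition is not sufficient. As an application, the Glauber dynamics for proper $q$-colourings mixes in $O(n\log n)$ steps when $q\ge(11/6+\varepsilon)\Delta$, with no restriction on the maximum degree $\Delta$.
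\end{abstract}

\section{Introduction}

\textit{Gibbs measures.} Let $\Lambda$ be a set of $n$ sites. Site $i$ carries a Polish space $\X_i$ and a measure $\rho_i$ of total mass at most $1$. The product $\X=\prod_i\X_i$ is equipped with the Hamming distance $d$, to which $\|\cdot\|_\Lip$ and the Wasserstein distance $W_1$ refer. We are given measurable potentials $\phi_{ij}:\X_i\times\X_j\to[0,+\infty]$ with $\phi_{ij}(a,b)=\phi_{ji}(b,a)$ and $\phi_{ii}=0$, and we put
\[
\psi_{ij}=e^{-\phi_{ij}},\qquad v_{ij}=1-\psi_{ij}.
\]
For $B\subset\Lambda$ and any $x\in\X$, the Gibbs measure in $B$ with boundary condition $x$ is the probability measure
\[
\mu_B^x(dy)\propto\prod_{\{i,j\}\cap B\ne\emptyset}\psi_{ij}(y_i,y_j)\prod_{i\in B}\rho_i(dy_i),\qquad y=x\text{ off }B .
\]
We abbreviate $\mu=\mu_\Lambda^x$ and $\mu_i^x=\mu_{\{i\}}^x$. Only two parameters of the model will enter our estimates:
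\begin{equation}\label{Kkappa}
K:=\sup_{i,a}\sum_j\int v_{ij}(a,b)\,\rho_j(db),\qquad
\kappa:=\inf_{i,j,b,x}\int\psi_{ij}(a,b)\prod_k\psi_{ik}(a,x_k)\,\rho_i(da).
\end{equation}
The number $K$ is the analogue of $z\int(1-e^{-\phi})$ for a continuous gas. It is \emph{not} assumed to be small. We assume throughout that $\kappa>0$: a site keeps some room whatever the other sites do, even if one more constraint is imposed on it. This makes every $\mu_B^x$ well defined.

For example, take potentials of any sign with $\sup_i\sum_j\operatorname{osc}\phi_{ij}\le K_0$, and arbitrary external fields, absorbed in probability measures $\rho_i$. After adding constants, $K\le K_0$ and $\kappa\ge e^{-2K_0}$. For proper $q$-colourings of a graph of maximum degree $\Delta$, we have $K\le\Delta/q$ and $\kappa\ge1-(\Delta+1)/q$.

\textit{The entropy inequality.} Let $\pi=\mu_B^x$. The Glauber dynamics of $\pi$ has generator $\sum_{i\in B}(\mu_i^yf-f(y))$. We consider the following inequalities, for bounded measurable $f$ (with $f\ge0$ in the second one and $\inf f>0$ in the third one):
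\begin{align}
\Var_\pi f&\le C_P\sum_{i\in B}\int\Var_{\mu_i^y}f\;\pi(dy),\tag{P}\label{P}\\
\Ent_\pi f&\le C_E\sum_{i\in B}\int\Ent_{\mu_i^y}f\;\pi(dy),\tag{E}\label{E}\\
\Ent_\pi f&\le C_L\sum_{i\in B}\int\Cov_{\mu_i^y}(f,\log f)\;\pi(dy).\tag{LS}\label{LS}
\end{align}
Here $\Ent_\pi f=\pi(f\log f)-\pi(f)\log\pi(f)$. These are the Poincar\'e inequality, the approximate tensorization of entropy and the $L^1$-log-Sobolev inequality. The last one says that the relative entropy $H(\cdot|\pi)$ decays at rate $1/C_L$ along the dynamics. Jensen's inequality gives \eqref{E}$\Rightarrow$\eqref{LS} with $C_L=C_E$, and linearization gives \eqref{LS}$\Rightarrow$\eqref{P} with $C_P=2C_L$. We say that an inequality holds \emph{uniformly} if it holds for all $B$ and all $x$ with the same constant.

Dobrushin's uniqueness condition \cite{Dob} yields \eqref{P} and a transportation inequality on arbitrary spin spaces; see Wu \cite{Wu}. Ma, Shen, Wang and Wu \cite{MSWW} obtained Poissonian transportation inequalities for non-negative potentials, and asked whether Dobrushin's condition also yields \eqref{LS}. Dai Pra and Posta \cite{DPP} answered this for gases with birth and death dynamics, the setting of \cite{MSWW}. For such gases, G\"obel et al.\ \cite{GJ} recently showed that a uniform spectral gap implies strong spatial mixing.

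For general spins, the known criteria for \eqref{E} or \eqref{LS} carry a further restriction. Stroock and Zegarlinski \cite{SZ} treat finite-range systems on $\mathbb Z^d$. Marton \cite{Mar} works under a Dobrushin condition, with a constant that depends on the smallest conditional probability. The criteria of \cite{CMT,CMS} require a weak dependence that is stronger than Dobrushin's. Chen, Liu and Vigoda \cite{CLV} and Blanca et al.\ \cite{BCC} go beyond weak dependence, and their theory gives \eqref{P}$\Rightarrow$\eqref{E} when combined with \cite{AJK}; but the constants blow up with the degree and with the inverse of the smallest marginal. The dependence on the degree has been removed for two-spin models \cite{CE,CFYZ}. For many spins and unbounded degree, Chen and Feng \cite{CF} obtained optimal bounds on the spectral gap.

\textit{Objective and organization.} We remove these restrictions. With constants depending only on $K$, $\kappa$ and the constant in the hypothesis, we prove that:
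\begin{enumerate}
\item[(1)] the uniform inequalities \eqref{P}, \eqref{E}, \eqref{LS} are equivalent to each other and to a uniform transportation inequality of Bernstein type (Theorem \ref{main});
\item[(2)] all of them hold under coupling independence (Theorem \ref{CI}) and under Dobrushin's condition (Corollary \ref{dob}).
\end{enumerate}
The dependence on $\kappa$ cannot be removed, even under Dobrushin's condition (Remark \ref{counter}).

As an illustration, consider the proper $q$-colourings of a graph with $n$ vertices and maximum degree $\Delta$. For $q\ge(11/6+\varepsilon)\Delta$, Vigoda \cite{Vig} proved optimal mixing for a dynamics that flips clusters, and polynomial mixing for the Glauber dynamics. The optimal order $n\log n$ for the Glauber dynamics was later obtained for bounded $\Delta$ \cite{BCC,Liu}. We obtain it for all $\Delta$ (Theorem \ref{col}). To our knowledge, this is the first such bound on general graphs below Jerrum's threshold $2\Delta$ \cite{Jer}.

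Section \ref{s2} derives \eqref{E} from a transportation inequality, by a differential inequality for the entropy in a random set of sites. Section \ref{s3} derives the transportation inequality from \eqref{P}. Section \ref{s4} deals with coupling independence and Dobrushin's condition, and Section \ref{s5} with colourings. Revealing the sites in random order is a device of \cite{Mar,CLV,CE}, and the use of a one-sided bound on marginals comes from \cite{CE,CFYZ}. The main new points are Step 3 in the proof of Theorem \ref{TtoE} and the proof of Proposition \ref{PtoT}.

From now on, $C$ denotes a constant, changing from line to line, which depends only on $K$, $\kappa$ and the constant in the hypothesis under discussion.

\section{From transportation to entropy}\label{s2}

\textit{Two elementary estimates.} Put
\[
g^B_{i,a}(y):=\prod_{k\in B}\psi_{ik}(a,y_k),\qquad Z_i(y):=\int g^\Lambda_{i,a}(y)\,\rho_i(da)\in[\kappa,1].
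\]
Neither function depends on $y_i$. Given $\pi=\mu_B^x$ and $i\in B$, we write $\pi_i$ for the $i$th marginal of $\pi$, and
\begin{equation}\label{rhobar}
\bar\rho_i(da):=g_{i,a}^{\Lambda\setminus B}(x)\,\rho_i(da).
\end{equation}

\begin{lem}\label{lower}
Let $\pi=\mu_B^x$, $c_0:=(\kappa/e)^{2K/\kappa}$ and $M:=1/(\kappa c_0)$. Then $\pi(g^B_{i,a})\ge c_0$ for all $i\in\Lambda$ and $a\in\X_i$. If $i\in B$ and $y=x$ off $B$, then
\[
c_0\bar\rho_i\le\pi_i\le\bar\rho_i/\kappa,\qquad \mu_i^y\le\bar\rho_i/\kappa\le M\pi_i .
\]
\end{lem}

\begin{proof}
Let $t_k=\int v_{ik}(a,b)\rho_k(db)$. By \eqref{Kkappa}, for every $y$,
\[
\mu_k^y\big(\psi_{ik}(a,\cdot)\big)\ge\max(\kappa,1-t_k/\kappa)\ge(\kappa/e)^{2t_k/\kappa}.
\]
We remove the factors of $g^B_{i,a}$ one at a time, conditioning each time on all the other coordinates. Since $\sum_kt_k\le K$, this gives the first claim. The others follow from $\mu_i^y(da)=\bar\rho_i(da)\,g^B_{i,a}(y)/Z_i(y)$ and $\pi_i=\int\mu_i^y\,\pi(dy)$.
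\end{proof}

Let $h^2(\alpha,\beta)=\int(\sqrt{d\alpha}-\sqrt{d\beta})^2$ be the squared Hellinger distance between finite measures. It decreases under sub-Markov kernels, and $h^2\le H$ for probability measures.

\begin{lem}\label{hell}
If $\alpha\ll\beta$ and $m\le M\beta$ are probability measures, then
\[
H(\alpha|\beta)\le C_M\,h^2(\alpha,\beta)+2H(\alpha|m).
\]
\end{lem}

\begin{proof}
Write $H(\alpha|\beta)=\int\theta(r)\,d\beta$, with $r=d\alpha/d\beta$ and $\theta(r)=r\log r-r+1\ge0$. On $\{r\le e^2M^2\}$ we have $\theta(r)\le C_M(\sqrt r-1)^2$. We may assume that $u=d\alpha/dm$ exists. On the complement $A$ of the previous set, $u\ge r/M\ge e\sqrt r$. Hence
\[
H(\alpha|m)\ge\int_A(\log u-1)\,d\alpha\ge\tfrac12\int_A\log r\,d\alpha\ge\tfrac12\int_A\theta(r)\,d\beta .\qedhere
\]
\end{proof}

\textit{A restricted transportation inequality.} Only two kinds of observables are needed.

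\begin{definition}
The \emph{test functions} for $\pi=\mu_B^x$ are the following, where the $f_i$ are measurable and $|f_i|\le1$:
\begin{align*}
\text{type I:}\quad&G(y)=\sum_{k\in B}f_k(y_k),&\|f\|^2&:=\sum_{k\in B}\pi_k(f_k^2);\\
\text{type II:}\quad&G(y)=\sum_{i\notin B}\int f_i(a)\,g^B_{i,a}(y)\,\rho_i(da),&\|f\|^2&:=\sum_{i\notin B}\rho_i(f_i^2).
\end{align*}
We say that $\pi$ satisfies \eqref{T0} if, for all test functions $G$ and all probability measures $\nu$,
\begin{equation}\tag{T$_0$}\label{T0}
\nu(G)-\pi(G)\le C_0\Big(\|f\|\sqrt{H(\nu|\pi)}+H(\nu|\pi)\Big).
\end{equation}
\end{definition}

As functions of $y_B$, test functions of type I satisfy $\|G\|_\Lip\le2$, and those of type II satisfy $\|G\|_\Lip\le2K$.

\begin{theorem}\label{TtoE}
If \eqref{T0} holds uniformly, then \eqref{E} holds uniformly, with $C_E$ depending only on $K$, $\kappa$ and $C_0$.
\end{theorem}

\begin{proof}
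\textit{Step 1. A reformulation.} For $\pi=\mu_B^x$ and $\nu\ll\pi$, with marginals $\nu_k$, we claim that
\begin{equation}\label{Tstar}
\sum_{k\in B}h^2(\nu_k,\pi_k)+\sum_{i\notin B}\int\big(\nu(g^B_{i,a})-\pi(g^B_{i,a})\big)^2\rho_i(da)\le CH(\nu|\pi).
\end{equation}
For the second sum, take $G$ of type II with $f_i(a)=\nu(g^B_{i,a})-\pi(g^B_{i,a})$. Then $\nu(G)-\pi(G)=\|f\|^2$, and \eqref{T0} gives $\|f\|^2\le CH(\nu|\pi)$. For the first sum, let $r_k=d\nu_k/d\pi_k$ and take $G$ of type I with $f_k=(r_k-1)/(r_k+1)$. Then
\[
\nu(G)-\pi(G)=\sum_k\pi_k\Big(\frac{(r_k-1)^2}{r_k+1}\Big).
\]
This dominates both $\|f\|^2$ and $\sum_kh^2(\nu_k,\pi_k)$, and we conclude in the same way.

\textit{Step 2. Removing a site.} We prove \eqref{E} for $\mu$. For another Gibbs measure $\mu_{B_0}^{x}$ the proof is identical, with all sites and sets taken in $B_0$. Let $\nu=f\mu$ be a probability measure with bounded density. Let $\nu_B^x$ be its conditional law given the coordinates off $B$, and $\nu_i^x=\nu_{\{i\}}^x$. Put
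\[
\Phi(B):=\int H(\nu_B^x|\mu_B^x)\,\nu(dx),\qquad b_i:=\Phi(\{i\}),\qquad b:=\sum_ib_i .
\]
We have to show that $\Phi(\Lambda)\le Cb$. By the chain rule, for $i\in B$,
\[
a_i(B):=\Phi(B)-\Phi(B\setminus\{i\})=\int H\big((\nu_B^x)_i\,\big|\,(\mu_B^x)_i\big)\,\nu(dx).
\]
Let $m=\int\mu_i^y\,\nu_B^x(dy)$. By Lemma \ref{lower}, $m\le M(\mu_B^x)_i$. By joint convexity of $H$,
\[
H\big((\nu_B^x)_i\,|\,m\big)\le\int H(\nu_i^y|\mu_i^y)\,\nu_B^x(dy).
\]
Lemma \ref{hell} therefore gives
\begin{equation}\label{ai}
a_i(B)\le2b_i+C\int h^2\big((\nu_B^x)_i,(\mu_B^x)_i\big)\,\nu(dx).
\end{equation}
Summing over $i$ and using \eqref{Tstar}, we get
\begin{equation}\label{in}
\sum_{i\in B}a_i(B)\le2\sum_{i\in B}b_i+C\Phi(B).
\end{equation}

\textit{Step 3. Adding a site.} We claim that also
\begin{equation}\label{out}
\sum_{i\notin B}a_i(B\cup\{i\})\le C\sum_{i\notin B}b_i+C\Phi(B).
\end{equation}
Fix $i\notin B$, and fix $x$ off $B'=B\cup\{i\}$. Write $\nu'=\nu_{B'}^x$, $\pi'=\mu_{B'}^x$ and $\nu'_i=r\pi'_i$. Let $\bar\rho$ be the measure \eqref{rhobar} for $B'$ and $i$, and let $g_a=g^B_{i,a}$.

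To a law $\lambda$ of configurations equal to $x$ off $B'$, we associate the measure
\[
Q_\lambda(da',da):=\lambda\big(g_a\,;\,y_i\in da'\big)\,\bar\rho(da)\qquad\text{on }\X_i\times\X_i .
\]
Since $\int g_a\,\bar\rho(da)=Z_i\le1$, this is the image of $\lambda$ under a sub-Markov kernel. If the conditional law of $y_i$ under $\lambda$ is $\mu_i^y$, then
\[
Q_\lambda(da',da)=\lambda(g_ag_{a'}/Z_i)\,\bar\rho(da')\,\bar\rho(da)
\]
is symmetric. This applies to $\pi'$, and to the law $\nu''$ obtained from $\nu'$ by resampling site $i$ according to $\mu_i^y$. Moreover,
\[
h^2(Q_{\nu'},Q_{\nu''})\le H(\nu'|\nu'')=\int H(\nu_i^y|\mu_i^y)\,\nu'(dy)=:\beta .
\]

Let $\gamma_\nu(a',a)=\nu'(g_a\,|\,y_i=a')$ and $\gamma_\mu(a',a)=\pi'(g_a\,|\,y_i=a')$. By Lemma \ref{lower}, $\gamma_\mu\ge c_0$. Define
\[
\widetilde Q(da',da):=r(a')\,Q_{\pi'}(da',da)=\gamma_\mu(a',a)\,\nu_i'(da')\,\bar\rho(da).
\]
The measure $Q_{\nu'}$ is given by the last expression with $\gamma_\nu$ in place of $\gamma_\mu$. Hence
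\[
h^2(\widetilde Q,Q_{\nu'})\le\frac1{c_0}\iint(\gamma_\nu-\gamma_\mu)^2\,\nu'_i(da')\,\rho_i(da)=:\frac{\delta}{c_0}.
\]
So $\widetilde Q$ is close to the symmetric measure $Q_{\nu''}$. By the triangle inequality, its transpose $\widetilde Q^{\,\top}$ satisfies $h^2(\widetilde Q,\widetilde Q^{\,\top})\le C(\beta+\delta)$.

On the other hand, $Q_{\pi'}$ is symmetric and $Q_{\pi'}\ge c_0\,\pi_i'\otimes\bar\rho\ge c_0\kappa\,\pi'_i\otimes\pi'_i$. Therefore
\[
h^2(\widetilde Q,\widetilde Q^{\,\top})=\int\big(\sqrt{r(a')}-\sqrt{r(a)}\big)^2dQ_{\pi'}
\ge2c_0\kappa\Var_{\pi'_i}\sqrt r\ge c_0\kappa\,h^2(\nu'_i,\pi'_i).
\]
Thus $h^2(\nu_i',\pi_i')\le C(\beta+\delta)$. We integrate over $x$ with respect to $\nu$ and use \eqref{ai} for $B'$:
\[
a_i(B\cup\{i\})\le Cb_i+C\iint\big(\nu_B^x(g^B_{i,a})-\mu_B^x(g^B_{i,a})\big)^2\rho_i(da)\,\nu(dx).
\]
The conditioning on the right-hand side is the same for all $i\notin B$. We may therefore sum over $i$ and apply \eqref{Tstar}, which proves \eqref{out}.

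\textit{Step 4. A differential inequality.} Let $B_p$ contain each site independently with probability $p$, and let $\varphi(p)=\E\Phi(B_p)$. Then $\varphi'(p)=\sum_i\E\,a_i(B_p\cup\{i\})$, which can be written in two ways:
\[
\varphi'(p)=\frac1p\,\E\sum_{i\in B_p}a_i(B_p)=\frac1{1-p}\,\E\sum_{i\notin B_p}a_i(B_p\cup\{i\}).
\]
We use \eqref{in} for $p\ge1/2$ and \eqref{out} for $p\le1/2$. This gives $\varphi'\le C(b+\varphi)$ on $(0,1)$. Since $\varphi(0)=0$, we obtain $\Phi(\Lambda)=\varphi(1)\le e^Cb$.
\end{proof}

\section{The Poincar\'e inequality and transportation}\label{s3}

\textit{A transportation inequality of Bernstein type.} For $\pi=\mu_B^x$ and a bounded measurable function $G$ of $y_B$, define
\[
\sigma_k^2:=\sup_y\,\inf_{c\in\mathbb R}\int\big(G(y^{k,b})-c\big)^2\bar\rho_k(db),\qquad\sigma(G)^2:=\sum_{k\in B}\sigma_k^2,
\]
where $y^{k,b}$ is $y$ with its $k$th coordinate replaced by $b$. We say that $\pi$ satisfies \eqref{T} if, for all such $G$ and all $\nu$,
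\begin{equation}\tag{T}\label{T}
\nu(G)-\pi(G)\le C_T\Big(\sigma(G)\sqrt{H(\nu|\pi)}+\|G\|_\Lip\,H(\nu|\pi)\Big).
\end{equation}
Since $\sigma(G)^2\le|B|\,\|G\|_\Lip^2$ and $W_1\le|B|$, this contains the usual inequality $W_1(\nu,\pi)^2\le C|B|H(\nu|\pi)$. It is stronger, because $\sigma(G)$ takes into account how rarely $G$ changes.

The measure $\mu_B^x$ is itself a Gibbs measure on $B$, with reference measures $\bar\rho_i$. Its parameters are no worse than $K$ and $\kappa$, and its conditional measures are among ours. It therefore suffices to prove \eqref{T} for $\mu$. Until the end of Proposition \ref{PtoT}, $\sigma_k$ refers to $\mu$, so that $\bar\rho_k=\rho_k$ in its definition.

\begin{lem}\label{response}
Assume that \eqref{P} holds uniformly. For $\pi=\mu_B^y$ and $j\in B$, put
\[
\Delta_j(b):=\mu_{B\setminus\{j\}}^{y^{j,b}}(G)-\pi(G),\qquad b\in\X_j .
\]
Then $\sum_{j\in B}\int\Delta_j^2\,d\rho_j\le C\sum_{k\in B}\sigma_k^2$.
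\end{lem}

Note that the integral includes the values $b$ that the boundary condition forbids.

\begin{proof}
Let $w_{j,b}=g^B_{j,b}/Z_j$. Then $w_{j,b}\le1/\kappa$, and $\pi(w_{j,b})\ge c_0$ by Lemma \ref{lower}. The law of the coordinates in $B\setminus\{j\}$ under $\mu_{B\setminus\{j\}}^{y^{j,b}}$ has density $w_{j,b}/\pi(w_{j,b})$ with respect to their law under $\pi$. With $D_{j,b}(z)=G(z^{j,b})-G(z)$, it follows that
\begin{equation}\label{split}
\Delta_j(b)=\frac{\Cov_\pi(G,w_{j,b})}{\pi(w_{j,b})}+\frac{\pi(w_{j,b}D_{j,b})}{\pi(w_{j,b})}.
\end{equation}
The square of the last term is at most $M\pi(D_{j,b}^2)$. Since $\mu_j^z\le\rho_j/\kappa$, we have $\int\pi(D_{j,b}^2)\,\rho_j(db)\le2(1+1/\kappa)\sigma_j^2$. This deals with the last term of \eqref{split}.

For the first term, let $f_j(b)=\Cov_\pi(G,w_{j,b})$ and $W=\sum_{j\in B}\int f_j(b)w_{j,b}\,\rho_j(db)$. Then
\begin{equation}\label{cov}
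A:=\sum_{j\in B}\rho_j(f_j^2)=\Cov_\pi(G,W).
\end{equation}
Fix $k\in B$, and delete the factor $\psi_{jk}$ from the numerator and the denominator of $w_{j,b}(z)$. The result does not depend on $z_k$, and it differs from $w_{j,b}(z)$ by at most $\kappa^{-2}V_{jk}(b,z_k)$, where
\[
V_{jk}(b,c):=v_{jk}(b,c)+\int v_{jk}(a,c)\,\rho_j(da).
\]
By \eqref{Kkappa}, both $\sum_j\int V_{jk}(b,c)\rho_j(db)$ and $\sum_k\int V_{jk}(b,c)\rho_k(dc)$ are at most $2K$. So \eqref{P} and the Cauchy--Schwarz inequality give
\[
\Var_\pi W\le\frac{C_P}{\kappa^5}\sum_k\int\Big(\sum_j\int|f_j(b)|V_{jk}(b,c)\,\rho_j(db)\Big)^2\rho_k(dc)\le\frac{4K^2C_P}{\kappa^5}\,A .
\]
Also, $\Var_\pi G\le(C_P/\kappa)\sum_{k\in B}\sigma_k^2$ by \eqref{P}. Inserting both bounds in \eqref{cov} yields $A\le C\sum_{k\in B}\sigma_k^2$.
\end{proof}

Let $p^x_{B,k}$ be the density of the $k$th marginal of $\mu_B^x$ with respect to $\rho_k$. It is at most $1/\kappa$. The next estimate is linear in the number of modified boundary spins, whereas the triangle inequality would give a quadratic one.

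\begin{lem}\label{stab}
Assume that \eqref{P} holds uniformly. If $x$ and $y$ differ at $N$ sites off $B$, then
\[
\sum_{k\in B}\int(p^x_{B,k}-p^y_{B,k})^2\,d\rho_k\le CN .
\]
\end{lem}

\begin{proof}
Let $J$ be the set of these sites. For $A\subset J$, let $\pi_A$ be the Gibbs measure in $B$ whose boundary condition is $y$ on $A$ and $x$ elsewhere. Let $F(z)=\sum_{k\in B}f_k(z_k)$ with bounded $f_k$, and $|f|^2=\sum_k\rho_k(f_k^2)$. By duality, it suffices to prove
\begin{equation}\label{dual}
|\pi_J(F)-\pi_\emptyset(F)|\le C|f|\sqrt N .
\end{equation}
By \eqref{P}, $\Var_{\pi_A}F\le C|f|^2$ for every $A$.

Let $j\in J\setminus A$. Tilting $\pi_A$ by $g^B_{j,y_j}$ gives the same measure as tilting $\pi_{A\cup\{j\}}$ by $g^B_{j,x_j}$. Hence
\[
\pi_{A\cup\{j\}}(F)-\pi_A(F)=\frac{\Cov_{\pi_A}(F,g^B_{j,y_j})}{\pi_A(g^B_{j,y_j})}-\frac{\Cov_{\pi_{A\cup\{j\}}}(F,g^B_{j,x_j})}{\pi_{A\cup\{j\}}(g^B_{j,x_j})}.
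\]
Now let $A$ contain each site of $J$ independently with probability $u$. Differentiating in $u$ gives
\begin{equation}\label{russo}
\frac d{du}\E\,\pi_A(F)=\frac1{1-u}\,\E\Cov_{\pi_A}(F,W_A)-\frac1u\,\E\Cov_{\pi_A}(F,W'_A),
\end{equation}
where
\[
W_A=\sum_{j\in J\setminus A}\frac{g^B_{j,y_j}}{\pi_A(g^B_{j,y_j})},\qquad W'_A=\sum_{j\in A}\frac{g^B_{j,x_j}}{\pi_A(g^B_{j,x_j})}.
\]
For $k\in B$ and $c\in\X_k$, write $v_j=v_{jk}(y_j,c)$ and $s=\sum_{j\in J}v_j$. Under $\pi_A$, the conditional law of the $k$th spin has density at most $\kappa^{-1}\prod_{j\in A}(1-v_j)$ with respect to $\rho_k$. Deleting the factors $\psi_{jk}$ as before, we get from \eqref{P} and Lemma \ref{lower}
\[
\Var_{\pi_A}W_A\le\frac{C_P}{\kappa c_0^2}\sum_{k\in B}\int\Big(\sum_{j\in J\setminus A}v_j\Big)^2\prod_{j\in A}(1-v_j)\,\rho_k(dc).
\]
Expanding the square, we see that the expectation of the integrand over $A$ is at most
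\[
(1-u)s+(1-u)^2s^2e^{-u(s-2)}\le e\,\frac{1-u}u\,s .
\]
Since $\sum_k\int s\,d\rho_k\le KN$, we obtain $\E\Var_{\pi_A}W_A\le CN(1-u)/u$. Exchanging the roles of $x$ and $y$ gives $\E\Var_{\pi_A}W'_A\le CNu/(1-u)$. So \eqref{russo} is bounded in absolute value by $C|f|\sqrt{N/(u(1-u))}$. Integration over $(0,1)$ gives \eqref{dual}.
\end{proof}

\begin{prop}\label{PtoT}
If \eqref{P} holds uniformly, then \eqref{T} holds uniformly, with $C_T$ depending only on $K$, $\kappa$ and $C_P$.
\end{prop}

\begin{proof}
Let $H:=H(\nu|\mu)<\infty$ and let $X$ have law $\nu$. We reveal the coordinates of $X$ in an independent, uniformly random order. At the same time we build a configuration $Y$, which stays close to $X$ and has bounded conditional densities.

\textit{Step 1. Construction of $Y$.} Suppose that the set $B$ of unrevealed sites has size $m$, and that $X$ and $Y$ are known off $B$. For $j\in B$, let $u_j$ be the density with respect to $\rho_j$ of the conditional law of $X_j$, and put
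\[
p_j=p^Y_{B,j},\qquad p'_j=p^X_{B,j},\qquad H_j=H(u_j\rho_j\,|\,p'_j\rho_j).
\]
Let $e_m=m^{-1}\E\sum_{j\in B}H_j$. The chain rule gives $\sum_{m=1}^ne_m=H$.

Put $R=e^2/\kappa$. If $j$ is the next site, we set $Y_j=X_j$ when $u_j(X_j)\le R$. Otherwise we draw $Y_j$ afresh from $p'_j\rho_j$. Given the past and $j$, the spin $Y_j$ has density
\[
q_j=u_j1_{\{u_j\le R\}}+\epsilon_jp'_j,\qquad\epsilon_j:=\int_{\{u_j>R\}}u_j\,d\rho_j .
\]
On $\{u_j>R\}$ we have $u_j\ge e^2p'_j$, so $\epsilon_j\le H_j$. Consequently,
\begin{equation}\label{dXY}
\E\,d(X,Y)\le H .
\end{equation}
On $\{u_j\le R\}$ we have $(u_j-p_j')^2\le4R(\sqrt{u_j}-\sqrt{p'_j})^2$. The integral of $(p'_j)^2$ over $\{u_j>R\}$ is at most $\epsilon_j/\kappa$, and so is the integral of $(\epsilon_jp_j')^2$ over $\X_j$. Hence $\int(q_j-p'_j)^2d\rho_j\le CH_j$. Together with Lemma \ref{stab} and \eqref{dXY}, this gives
\begin{equation}\label{qp}
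\E\sum_{j\in B}\int(q_j-p_j)^2\,d\rho_j\le C(me_m+H).
\end{equation}

\textit{Step 2. Telescoping.} As the sites are revealed, $\mu_B^Y(G)$ goes from $\mu(G)$ to $G(Y)$. Let $\Delta_j$ be as in Lemma \ref{response} with $y=Y$. Since $\int\Delta_jp_j\,d\rho_j=0$, the expected increment at the step where $|B|=m$ is
\[
\frac1m\,\E\sum_{j\in B}\int\Delta_j\,(q_j-p_j)\,d\rho_j .
\]
The set $B$ is uniform among the sets of size $m$, so $\E\sum_{k\in B}\sigma_k^2=(m/n)\,\sigma(G)^2$. By the Cauchy--Schwarz inequality, Lemma \ref{response} and \eqref{qp}, the increment is at most
\[
C\sigma(G)\Big(\sqrt{e_m/n}+\sqrt{H/(mn)}\Big).
\]
Summing over $m$ gives $\E G(Y)-\mu(G)\le C\sigma(G)\sqrt H$. Finally, $\nu(G)-\E G(Y)\le\|G\|_\Lip H$ by \eqref{dXY}.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
For a non-negative pair potential with parameters $K$ and $\kappa>0$, the following are equivalent:
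\begin{enumerate}
\item[(a)] the Poincar\'e inequality \eqref{P} holds uniformly;
\item[(b)] the transportation inequality \eqref{T} holds uniformly;
\item[(c)] the approximate tensorization of entropy \eqref{E} holds uniformly;
\item[(d)] the $L^1$-log-Sobolev inequality \eqref{LS} holds uniformly.
\end{enumerate}
More precisely, each of the constants $C_P,C_T,C_E,C_L$ can be bounded in terms of $K$, $\kappa$ and any one of the others.
\end{theorem}

\begin{proof}
We already know that (c)$\Rightarrow$(d)$\Rightarrow$(a)$\Rightarrow$(b). By Theorem \ref{TtoE}, it remains to check that \eqref{T} implies \eqref{T0}, that is, that $\sigma(G)\le C\|f\|$ for test functions.

For type I, Lemma \ref{lower} gives $\sigma(G)^2\le\sum_k\bar\rho_k(f_k^2)\le\|f\|^2/c_0$. For type II, deleting the factors $\psi_{ik}$ for a fixed $k$ gives
\[
\sigma_k^2\le\int\Big(\sum_{i\notin B}\int|f_i(a)|\,v_{ik}(a,b)\,\rho_i(da)\Big)^2\rho_k(db)\le Ks_k,
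\]
where
\begin{equation}\label{sk}
s_k:=\sum_{i\notin B}\iint f_i(a)^2\,v_{ik}(a,b)\,\rho_i(da)\,\rho_k(db).
\end{equation}
Since $\sum_ks_k\le K\|f\|^2$, the proof is complete.
\end{proof}

\begin{remark}
The bound on $C_E$ obtained in this way is exponential in a power of $C_P$. We make no claim that this dependence is sharp.
\end{remark}

\section{Coupling independence and Dobrushin's condition}\label{s4}

\textit{Coupling independence.} Following \cite{CZ,CF}, we say that the model is \emph{$\eta$-coupling independent} if, for every $B$ and all $x,y$ that differ at a single site off $B$, the laws of the spins in $B$ satisfy
\begin{equation}\label{eta}
W_1(\mu_B^x,\mu_B^y)\le\eta .
\end{equation}
An estimate of this kind underlies the martingale proofs of the transportation inequalities in \cite{Wu,MSWW}. It turns out to give the entropy inequality as well.

\begin{theorem}\label{CI}
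Under \eqref{eta}, the inequalities \eqref{P}, \eqref{T}, \eqref{E} and \eqref{LS} hold uniformly, with constants depending only on $K$, $\kappa$ and $\eta$.
\end{theorem}

\begin{proof}
By Theorems \ref{TtoE} and \ref{main}, it is enough to prove \eqref{T0} for $\pi=\mu_B^x$. Let $G$ be a test function. Define $s_k$ by \eqref{sk} for type II, and by $s_k=\pi_k(f_k^2)$ for type I. In both cases, $\sum_{k\in B}s_k\le C\|f\|^2$.

Let $\pi'=\mu_{B'}^y$, where $B'\subset B$ and $y=x$ off $B$. By \eqref{eta}, for every bounded function $F$ of the spins in $B'$ and every $T\subset B'$,
\begin{equation}\label{pin}
\big|\pi'(F\,|\,z_T)-\pi'(F)\big|\le(1+\eta)\,|T|\,\|F\|_\Lip .
\end{equation}

\textit{Step 1. Linear statistics.} Consider the operator that sends $(f_k)_{k\in B'}$ to $(\pi'(F|z_j)-\pi'(F))_{j\in B'}$, where $F=\sum_kf_k(z_k)$. It is symmetric on $\bigoplus_kL^2(\pi'_k)$. By \eqref{pin}, its norm on $L^\infty$ is at most $2(1+\eta)$. Duality and interpolation give the same bound on $L^2$, so
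\begin{equation}\label{SI}
\Var_{\pi'}\sum_{k\in B'}f_k(z_k)\le2(1+\eta)\sum_{k\in B'}\pi'_k(f_k^2).
\end{equation}
Let $\Delta_j=\pi'(G|z_j)-\pi'(G)$. Then $\sum_j\pi_j'(\Delta_j^2)=\Cov_{\pi'}(G,\sum_j\Delta_j)$, and \eqref{SI} implies
\begin{equation}\label{SIdual}
\sum_{j\in B'}\pi'_j(\Delta_j^2)\le2(1+\eta)\Var_{\pi'}G .
\end{equation}

\textit{Step 2. The variance of a test function.} We claim that
\begin{equation}\label{varG}
\Var_{\pi'}G\le C\sum_{k\in B'}s_k .
\end{equation}
For type I, this follows from \eqref{SI}, because $\pi'_k\le M\pi_k$ by Lemma \ref{lower}.

For type II, fix $i\notin B$ and $a\in\X_i$. Put $t_k=\int v_{ik}(a,b)\rho_k(db)$ and $t=\sum_{k\in B'}t_k\le K$. We expand $g^{B'}_{i,a}=\prod_{k\in B'}(1-v_{ik}(a,z_k))$. Since $\pi'(\prod_{k\in T}v_{ik}(a,z_k))\le\prod_{k\in T}(t_k/\kappa)$, the bound \eqref{pin} gives
\[
|\Cov_{\pi'}(g^{B'}_{i,a},F)|\le(1+\eta)\|F\|_\Lip\sum_{T\subset B'}|T|\prod_{k\in T}\frac{t_k}\kappa\le Ct\,\|F\|_\Lip .
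\]
We apply this to $F=\sum_{i'\notin B}\int\pm g^{B'}_{i',a'}\,\rho_{i'}(da')$, with suitable signs depending on $(i',a')$. As $\|F\|_\Lip\le2K$, we get
\[
\sum_{i'\notin B}\int\big|\Cov_{\pi'}(g^{B'}_{i,a},g^{B'}_{i',a'})\big|\,\rho_{i'}(da')\le Ct .
\]
Under $\pi'$ we have $G=\sum_{i\notin B}\int\tilde f_i(a)\,g^{B'}_{i,a}\,\rho_i(da)$ with $|\tilde f_i|\le|f_i|$. Expanding the variance and using $2|\tilde f\tilde f'|\le\tilde f^2+\tilde f'^2$, we obtain \eqref{varG}.

\textit{Step 3. Telescoping.} Let $X$ have law $\nu$, with $H=H(\nu|\pi)<\infty$. Reveal the $N=|B|$ sites in random order, and let $B'$ be the unrevealed set, of size $m$. Put $\pi'=\mu_{B'}^X$. Let $\nu'_j$ be the conditional law of $X_j$, and put $H_j=H(\nu'_j|\pi'_j)$ and $e_m=m^{-1}\E\sum_{j\in B'}H_j$. Again $\sum_me_m=H$.

By \eqref{pin}, $|\Delta_j|\le C$. The inequality $|u-p|\le2\sqrt p\,|\sqrt u-\sqrt p|+(\sqrt u-\sqrt p)^2$ then gives
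\[
\int\Delta_j\,d(\nu_j'-\pi'_j)\le2\sqrt{\pi'_j(\Delta_j^2)\,H_j}+CH_j .
\]
We average over $j\in B'$ and use \eqref{SIdual}, \eqref{varG} and $\E\sum_{k\in B'}s_k\le C(m/N)\|f\|^2$. The expected increment of $\mu_{B'}^X(G)$ at this step is thus at most $C\|f\|\sqrt{e_m/N}+Ce_m$. Summing over $m$ proves \eqref{T0}.
\end{proof}

\textit{Dobrushin's condition.} The interdependence matrix is
\[
c_{ij}:=\sup_{x=y\text{ off }j}\ \sup_A|\mu_i^x(A)-\mu_i^y(A)| .
\]
Let $r$ be its spectral radius. Dobrushin's condition $D:=\max_j\sum_ic_{ij}<1$ implies $r\le D<1$.

\begin{cor}\label{dob}
If $r<1$, then \eqref{T}, \eqref{E} and \eqref{LS} hold uniformly, with constants depending only on $K$, $\kappa$ and $1-r$.
\end{cor}

\begin{proof}
Wu \cite{Wu} proved that \eqref{P} holds with $C_P=1/(1-r)$ whenever the spectral radius $r$ of the interdependence matrix is less than $1$. The matrix of $\mu_B^x$ is dominated by a principal submatrix of $(c_{ij})$, so \eqref{P} holds uniformly. Theorem \ref{main} applies.
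\end{proof}

When $D<1$, one may instead use Dobrushin's comparison theorem \cite{Dob}, which gives \eqref{eta} with $\eta=D/(1-D)$, and then Theorem \ref{CI}.

\begin{remark}\label{counter}
Dobrushin's condition alone does not imply \eqref{LS}. The following example adapts the three-state chain of M\"unch \cite{Mun}. Take two sites, with $\rho_i$ uniform on $\{0,1\}$. Let $\psi_{12}(0,0)=1$, and $\psi_{12}=\epsilon$ otherwise. Then $K\le1$ and $D<1/2$, while $\kappa\to0$ as $\epsilon\to0$. With $\ell=\log(1/\epsilon)$, let
\[
f(0,0)=\epsilon,\qquad f(0,1)=f(1,0)=1,\qquad f(1,1)=\ell .
\]
Then $\Ent_\mu f\sim\epsilon\ell^2$, whereas the sum in \eqref{LS} is asymptotic to $\epsilon\ell\log\ell$. Hence $C_L\to\infty$, although $C_P\le2$.
\end{remark}

\begin{remark}
Corollary \ref{dob} covers the continuous gas with a fixed number $N$ of particles in a bounded set $E\subset\mathbb R^d$, for any even potential $\phi\ge0$, hard spheres included. The sites are the labels of the particles, and $\rho_i$ is uniform on $E$. With $t=|E|^{-1}\int(1-e^{-\phi})$ and $Nt<1$, we have $K\le Nt$, $\kappa\ge1-Nt$ and $c_{ij}\le t/(1-Nt)$. So \eqref{E} holds with a constant depending only on $\varepsilon$ as soon as $Nt\le1/2-\varepsilon$.
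\end{remark}

\section{Proper colourings}\label{s5}

\textit{The model.} Let $\Lambda$ be the vertex set of a graph of maximum degree at most $\Delta$, where $\Delta\ge3$. Let $\rho_i$ be uniform on $[q]=\{1,\dots,q\}$. Put $\psi_{ij}(a,b)=1_{a\ne b}$ on edges, and $\psi_{ij}=1$ otherwise. Then $\mu$ is uniform on the proper colourings. One step of the discrete Glauber dynamics resamples a uniformly chosen vertex.

We check \eqref{eta} in two cases. Both arguments are known in substance, from \cite{BCC,Liu} and \cite{GMP,FGYZ,CF} respectively. We give them because we need all boundary conditions and a constant free of $\Delta$.

\begin{lem}\label{flip}
If $\gamma:=q-11\Delta/6>0$, then \eqref{eta} holds with $\eta=12\Delta/\gamma$.
\end{lem}

\begin{proof}
We first recall Vigoda's result \cite{Vig}. Take a labelling of a graph by $[q]$, proper or not, and two colours $c\ne c'$. A \emph{$\{c,c'\}$-cluster} is a connected component of the graph formed by the vertices coloured $c$ or $c'$ and the edges joining a $c$-vertex to a $c'$-vertex. Flipping it exchanges the two colours on it. There are numbers $p_s\in[0,1]$, vanishing for $s\ge7$, with the following property. On a graph with $n'$ vertices and maximum degree at most $\Delta$, consider the chain that flips each cluster $S$ with probability $p_{|S|}/(n'q)$. Its steps from two labellings at distance $1$ can be coupled so that the expected distance is at most $1-\gamma/(n'q)$.

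Fix $B$ and $x$. Call a cluster of the graph induced on $B$ \emph{blocked} if one of its vertices has a neighbour off $B$ carrying the other colour of the pair. Let $L^x$ be the generator on $[q]^B$ that flips each unblocked cluster $S$ at rate $p_{|S|}$. It is reversible for $\mu_B^x$.

Let $\sigma,\tau\in[q]^B$ differ at one vertex. Replace each edge from $u\in B$ to $j\notin B$ by an edge from $u$ to a new vertex of colour $x_j$. Attach to this new vertex two paths with seven vertices each. Colour one of them alternately $\sigma_u,x_j,\dots$ and the other alternately $\tau_u,x_j,\dots$. The new graph has maximum degree at most $\Delta$, and its size $n'$ does not depend on $\sigma,\tau$. In it, the blocked clusters have become too large to be flipped. So one step of Vigoda's chain from $\sigma$ or from $\tau$, restricted to $B$, is one step of $I+L^x/(n'q)$. It follows that
\[
\|e^{tL^x}F\|_\Lip\le e^{-\gamma t}\|F\|_\Lip .
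\]

Let $\|F\|_\Lip\le1$ and $U=\int_0^\infty(e^{tL^x}F-\mu_B^x(F))\,dt$. Then $\|U\|_\Lip\le1/\gamma$ and
\[
\mu_B^y(F)-\mu_B^x(F)=\mu_B^y\big((L^y-L^x)U\big).
\]
Suppose that $x$ and $y$ differ only at $j$. A cluster that is blocked for only one of them contains a neighbour $u$ of $j$, and its colour pair is $\{\sigma_u,x_j\}$ or $\{\sigma_u,y_j\}$. There are at most $2\Delta$ such clusters. Each is flipped at rate at most $1$, and a flip changes at most $6$ vertices. Hence $|(L^y-L^x)U|\le12\Delta/\gamma$.
\end{proof}

Let $\alpha=1.763\ldots$ be the solution of $\alpha=e^{1/\alpha}$.

\begin{lem}\label{tri}
If the graph is triangle-free, $q\ge(\alpha+\varepsilon)\Delta$ and $\Delta\ge\Delta_0(\varepsilon)$, then \eqref{eta} holds with $\eta$ depending only on $\varepsilon$.
\end{lem}

\begin{proof}
An \emph{instance} consists of a set $B$ and lists $L_v\subset[q]$ with $|L_v|\ge q-\Delta+\deg_B(v)$ for $v\in B$. We equip it with the uniform measure on proper colourings from the lists. Every $\mu_B^x$ is of this form. Colouring a vertex and deleting its colour from the lists of its neighbours produces another instance.

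Let $P$ be the probability that a vertex $u$ receives a given colour in some instance. Put $k=\deg_B(u)$ and $l=|L_u|$. Clearly $P\le1/(q-\Delta)$. Also $P\le1/\E A$, where $A$ is the number of colours of $L_u$ left available by a uniform colouring of $B\setminus\{u\}$ from the same lists.

Condition on the colours of the non-neighbours of $u$. As there are no triangles, the neighbours $w$ are then independent. Each is uniform on at least $s=q-\Delta+1$ colours; call its law $p_w$. With $\theta=s/(s-1)$, we have $\prod_c(1-p_w(c))\ge(1-1/s)^s\ge e^{-\theta}$. By the inequality of arithmetic and geometric means,
\[
\sum_{c\in L_u}\prod_w(1-p_w(c))\ge l\,e^{-\theta k/l}.
\]
Since $k/l\le\Delta/q\le1/(\alpha+\varepsilon)$, we get $kP\le(k/l)e^{\theta k/l}\le1-c_\varepsilon$ for large $\Delta$, where $c_\varepsilon>0$.

Call two instances \emph{adjacent} if their lists agree except at one vertex $u$, where they are $L\setminus\{b\}$ and $L\setminus\{b'\}$ for some set $L$. Let $\xi_N$ be the largest $W_1$-distance between adjacent instances with at most $N$ vertices. The total variation distance between the two laws of the colour of $u$ is the larger of the probability of $b'$ in the first instance and that of $b$ in the second. Couple these two colours optimally. If they agree, the remaining instances coincide. If not, the remaining instances are joined by a chain of at most $\deg_B(u)$ adjacent pairs. Hence
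\[
\xi_N\le\frac1{q-\Delta}+(1-c_\varepsilon)\,\xi_{N-1},\qquad\text{so}\qquad\xi_N\le\frac1{c_\varepsilon(q-\Delta)}.
\]
Changing one boundary spin amounts to a chain of at most $\Delta$ adjacent pairs. So \eqref{eta} holds with $\eta=1/(c_\varepsilon(\alpha-1))$.
\end{proof}

\begin{theorem}\label{col}
Let $\varepsilon>0$. Assume either that $q\ge(11/6+\varepsilon)\Delta$, or that the graph is triangle-free, $q\ge(\alpha+\varepsilon)\Delta$ and $\Delta\ge\Delta_0(\varepsilon)$. Then the uniform measure on proper colourings satisfies \eqref{E} and \eqref{LS} with a constant $C(\varepsilon)$ independent of $n$, $q$ and $\Delta$. From any proper colouring, the Glauber dynamics is within total variation distance $\delta$ of equilibrium after
\[
\Big\lceil C(\varepsilon)\,n\log\frac{n\log q}{\delta^2}\Big\rceil
\]
steps.
\end{theorem}

\begin{proof}
We have $K\le1$ and $\kappa\ge1-(\Delta+1)/q\ge1/5$. Lemmas \ref{flip} and \ref{tri} and Theorem \ref{CI} give \eqref{E}, and hence \eqref{LS}.

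In the notation of Section \ref{s2}, resampling the vertex $i$ decreases $H(\nu|\mu)$ by exactly $b_i$. By convexity and \eqref{E}, one step of the dynamics multiplies the relative entropy by at most $1-1/(C(\varepsilon)n)$. The initial entropy is at most $n\log q$, and Pinsker's inequality completes the proof.
\end{proof}

\begin{remark}
The mixing time is thus $O(n\log n)$ when $q\le3\Delta\le3n$. For $q>3\Delta$ the same order is classical \cite{Jer}. In the triangle-free case, it was known for bounded $\Delta$ \cite{CLV}. For unbounded $\Delta$, Chen and Feng \cite{CF} proved that the relaxation time is $O(n)$, which gives the mixing bound $O(n^2\log q)$. By Theorem \ref{main}, whenever $q\ge(1+\varepsilon)(\Delta+1)$, any Poincar\'e inequality for colourings that is uniform over boundary conditions now yields the entropy inequality, and with it the mixing bound of Theorem \ref{col}.
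\end{remark}

\end{document}
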